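\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{\indent Theorem}[section]
\newtheorem{cor}[thm]{\indent Corollary}
\newtheorem{lem}[thm]{\indent Lemma}
\newtheorem{prop}[thm]{\indent Proposition}
\numberwithin{equation}{section}
\renewcommand{\proofname}{\indent\sc Proof}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\CC{\mathbb C}
\def\cO{\mathcal O}\def\cG{\mathcal G}\def\ga{\mathfrak a}\def\gd{\mathfrak d}
\def\N{\mathrm N}\def\Tr{\mathrm{Tr}}\def\eps{\varepsilon}\def\br{\mathbf r}

\begin{document}
\title{\bf Representation of integers\\ by cyclotomic norm forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be the norm form of a module of rank $n$, in general position, in a Galois number field of degree $d>n$. We prove that, for $n\ge 3d/4$, the number of integers of absolute value at most $Z$ represented by $F$ is asymptotic to $C_FZ^{n/d}$. Almost all these integers have only one representation, up to a finite group of automorphisms. For $n>3d/4$ the error term saves a power of $Z$. This carries the theorems of Hooley and of Stewart and Xiao on binary forms over to forms in arbitrarily many variables, whose degree may be as small as $n+1$. We work out the constant for the cyclotomic forms $\prod_\zeta(X_1+X_2\zeta+\cdots+X_n\zeta^{n-1})$.
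\end{abstract}

\section{Introduction}

For a form $F$ of degree $d$ in $n$ variables with integer coefficients, let $R_F(Z)$ be the number of integers $m$ with $0<|m|\le Z$ which are values of $F$ on $\Z^n$. Let $A_F$ be the volume of the region $|F|\le1$ in $\R^n$. P.~Erd\H os and K.~Mahler \cite{EM} proved that $R_F(Z)\gg Z^{2/d}$ for irreducible binary forms of degree $d\ge3$. An asymptotic formula requires more: one has to show that the equation $F(x)=F(y)$ has few solutions besides the obvious ones. Hooley \cite{H} did this for irreducible cubic forms of non-square discriminant, and Stewart and Xiao \cite{SX} did it for all binary forms of degree $d\ge3$ and nonzero discriminant. The integers represented by the cyclotomic binary forms $\Phi_k(X,Y)$ were counted by Fouvry, Levesque and Waldschmidt \cite{FLW}, and then, for $\varphi(k)\ge4$, by Fouvry and Waldschmidt \cite{FW}.

In more variables, the role of the irreducible binary forms is taken by the norm forms. Thunder \cite{T} showed that, for a nondegenerate norm form with $d>n$, the inequality $|F(x)|\le Z$ has asymptotically $A_FZ^{n/d}$ solutions; see also \cite{S}. This does not tell how many distinct values occur. The proof in \cite{SX} rests on the determinant method, which in higher dimension needs a very large degree. For sums of $n$ powers, Salberger and Wooley \cite{SW} assume $d\ge(2n-1)^{4n}$. When $d$ is close to $n$, the values of $F$ are almost dense and coincidences are hardest to exclude. This is the range treated here. We know of no earlier asymptotic formula for $R_F(Z)$ in it with $n\ge3$.

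Let $K\subset\CC$ be a Galois extension of $\Q$ of degree $d$, with group $G$, ring of integers $\cO$ and norm $\N$. For $\omega_1,\dots,\omega_n\in\cO$, set
$$
F(X_1,\dots,X_n)=\prod_{\sigma\in G}\bigl(\sigma(\omega_1)X_1+\cdots+\sigma(\omega_n)X_n\bigr).
$$
We say that $F$ is {\it in general position} if any $n$ of its $d$ linear factors are independent. For $n=2$ this means that the discriminant is not zero. We identify $\Z^n$ with $M=\sum\Z\omega_i$ and we write $V=\Q M$. Let $\cG$ be the group of the maps
$$
V\to V,\quad x\mapsto\kappa\,\sigma(x)\qquad(\sigma\in G,\ \kappa\in K,\ \N\kappa=1,\ \kappa\,\sigma(V)=V).
$$
These maps preserve $F$. In our range there are at most $2d$ of them (see \S\ref{S2}). The number $\nu(x)$ of $g\in\cG$ with $gx\in M$ is then a periodic function of $x\in M$. The mean value of $1/\nu$ is a positive rational number, which we call $W_F$.

\begin{thm}\label{T1}
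Let $K/\Q$ be Galois of degree $d$, let $F$ be in general position, and assume $3d/4\le n<d$. Then $A_F$ is finite and
$$
R_F(Z)=W_FA_FZ^{n/d}+o(Z^{n/d})\qquad(Z\to\infty).
$$
For all but $o(Z^{n/d})$ of the integers counted by $R_F(Z)$, the representations lie in a single orbit of $\cG$. If $n>3d/4$, both error terms are $O(Z^{n/d-\delta})$, where $\delta>0$ depends only on $d$.
\end{thm}

The form is allowed to be degenerate, so that some of its values may be taken infinitely often.

For $\zeta$ a primitive $k$-th root of unity, define the {\it cyclotomic norm form}
$$
\Phi_{k,n}(X_1,\dots,X_n)=\N_{\Q(\zeta)/\Q}(X_1+X_2\zeta+\cdots+X_n\zeta^{n-1}).
$$
Thus $\Phi_{k,2}(X,-Y)=\Phi_k(X,Y)$.

\begin{cor}\label{C}
If $3\varphi(k)/4\le n<\varphi(k)$, then Theorem \ref{T1} holds for $F=\Phi_{k,n}$, with
$$
W_F=\begin{cases}1/(2\varphi(k))&\text{if } n=\varphi(k)-1,\\
1/4&\text{if } n\le\varphi(k)-2\text{ and }4\nmid k,\\
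1/8&\text{if } n\le\varphi(k)-2\text{ and }4\mid k.\end{cases}
$$
\end{cor}

The weights $1/4$ and $1/8$ are those found for binary forms in \cite{FW}. As an example, $F=\Phi_{8,3}=(X_1^2-X_3^2)^2+(X_2^2-2X_1X_3)^2$ takes the value $1$ infinitely often, and it represents asymptotically $\frac18A_FZ^{3/4}$ integers up to $Z$.

The main step towards Theorem \ref{T1} is the following bound. We put $\|x\|=(\sum_\sigma|\sigma x|^2)^{1/2}$.

\begin{thm}\label{T2}
Under the assumptions of Theorem \ref{T1}, let $E(B)$ be the number of $x\in M$ with $\|x\|\le B$ for which there exists $y\in M$ with
$$
\|y\|\le B,\qquad \N y=\N x,\qquad y\notin\cG x .
$$
Then $E(B)=o(B^n)$. If $n>3d/4$, then $E(B)\ll B^{n-\delta}$, where $\delta>0$ depends only on $d$.
\end{thm}

The idea of the proof is as follows. Since $K$ is Galois, the equation $\N x=\N y$ gives factorizations $(x)=\prod\ga_\sigma$ and $(y)=\prod\sigma\ga_\sigma$. If one factor is large, then $y$ depends linearly on $x$ once the other factors are fixed. If not, we multiply one factor by a unit modulo an auxiliary prime $q$, and we divide a second factor by the same unit. This fixes $x$ modulo $q$ but moves $y$, and a bilinear estimate shows that it hardly changes the count. Hence $y$ can seldom satisfy even one of the linear equations of $V$.

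The bilinear estimate, Proposition \ref{P}, is a variant of the Type II estimate in Maynard's work \cite{M} on primes represented by incomplete norm forms, where the threshold $3d/4$ also appears. From \cite{M} we take the reduction to lattices of rank $2n-d$, the recursion on their short vectors and the analysis of their determinants. We need arbitrary modules and a power saving, so we give a complete proof. Our argument leaves open the fields which are not Galois, as well as the range $n<3d/4$.

\section{Lattices in a number field}\label{S2}

From now on the assumptions of Theorem \ref{T1} are in force. We put
$$
c=d-n,\qquad\text{so that}\qquad c\ge1,\quad d\ge4c,\quad n\ge3c.
$$
Implied constants may depend on $K$, on $M$ and on the small parameters $\eps,\eta$. We have $\|xy\|\le\|x\|\,\|y\|$ and $\|x\|\ge|\N x|^{1/d}$. By the {\it divisor bound} we mean two standard facts. A nonzero ideal of norm at most $B^{O(1)}$ has $O(B^\eps)$ divisors. A fractional ideal has $O(B^\eps)$ generators whose conjugates all have modulus between $B^{-O(1)}$ and $B^{O(1)}$.

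Let $\Lambda$ be a lattice of rank $r$ in $K\otimes\R$, with successive minima $\lambda_1\le\dots\le\lambda_r$. Let $\Lambda(T)$ be the number of its points of norm at most $T$, and put $\Lambda^*(T)=\Lambda(T)-1$. There is a {\it reduced} basis $(v_i)$ with $\|\sum u_iv_i\|\asymp\sum|u_i|\lambda_i$ (see \cite[\S4]{M}), and
\begin{equation}\label{min}
\det\Lambda\asymp\prod_i\lambda_i,\qquad\Lambda(T)\asymp\prod_i(1+T/\lambda_i).
\end{equation}
Therefore, for $\lambda_1\le T'\le T$ and $\Delta\ge1$,
\begin{align}
\Lambda^*(T)&\ll(T/T')^r\Lambda^*(T'),\label{d1}\\
\Lambda^*(T)&\ll\Delta^{-1}(T/T')^r\Lambda^*(T')\qquad\text{if }\min\{T,\lambda_r\}\ge\Delta T'.\label{d2}
\end{align}
We also use Davenport's principle \cite{Dav}: a semialgebraic set of bounded complexity, contained in a box with sides $X_i\ge X\ge1$, contains a number of integer points equal to its volume plus $O(X^{-1}\prod X_i)$. In particular, if $\lambda_r\le T/\Delta$ and $\beta_r$ is the volume of the unit ball, then
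\begin{equation}\label{asy}
\Lambda^*(T)=\frac{\beta_rT^r}{\det\Lambda}\bigl(1+O(\Delta^{-1})\bigr).
\end{equation}

\begin{lem}\label{box}
Let $\ga$ be a nonzero ideal, let $V'\subset K$ be a subspace of dimension $r$, and let $T_\sigma>0$ satisfy $\prod T_\sigma=T^d$. The number of nonzero $x\in\ga\cap V'$ with $|\sigma x|\le T_\sigma$ for all $\sigma$ is $O\bigl(T^r(\N\ga)^{-r/d}\bigr)$.
\end{lem}

\begin{proof}
The map $x\mapsto(T\sigma(x)/T_\sigma)_\sigma$ sends $\ga\cap V'$ to a lattice of rank $r$ whose nonzero vectors have length at least $(\N\ga)^{1/d}$.
\end{proof}

The next lemma uses a familiar device; see \cite{Dan} for binary forms.

\begin{lem}\label{short}
For $A\ge1$ we have $\sum_{\N\ga\le A}\lambda_1(M\cap\ga)^{1-n}\ll A^{1/n+\eps}$.
\end{lem}

\begin{proof}
The index of $M\cap\ga$ in $M$ is at most $A$. So a shortest nonzero vector $v$ of $M\cap\ga$ has $\|v\|\ll A^{1/n}$. Each such $v$ lies in $O(A^\eps)$ ideals, and the sum of $\|v\|^{1-n}$ over these $v\in M$ is $O(A^{1/n})$.
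\end{proof}

Let $V^\perp$ be the orthogonal of $V$ for the trace form, and let $t_1,\dots,t_c\in\cO$ be a basis of it. In $K\otimes\CC=\CC^G$, the elements of $V^\perp\otimes\CC$ are the linear relations between the factors of $F$. General position thus means that
\begin{equation}\label{gp}
\text{a nonzero element of $V^\perp\otimes\CC$ has at most $c-1$ zero coordinates.}
\end{equation}
Equivalently, no $c\times c$ minor of the matrix $(\sigma t_i)$ vanishes. If $\kappa V=V$ with $\kappa\notin\Q$, then $\kappa$ has an eigenvector in $V^\perp\otimes\CC$. This vector has at least $d/2$ zero coordinates, against \eqref{gp}. Hence, in $\cG$, the automorphism $\sigma$ determines $\kappa$ up to sign, and $|\cG|\le2d$.

Let $\cO^\vee\supset\cO$ be the dual of $\cO$ for the trace form. For $a_1,a_2\in\cO$, put
$$
\Omega=\Omega(a_1,a_2)=a_1t_1\wedge\dots\wedge a_1t_c\wedge a_2t_1\wedge\dots\wedge a_2t_c\in{\textstyle\bigwedge^{2c}}\cO^\vee .
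$$
The coordinates of $\Omega$ are integral polynomials of degree $2c$ in $(a_1,a_2)$. We denote the greatest common divisor of their values by $g(\Omega)$. The pair $(a_1,a_2)$ is {\it independent} if $\Omega\ne0$. For $b\in\cO\setminus\{0\}$, set
$$
\Lambda_b=\{a\in\cO\mid ab\in V\}=\cO\cap(bV^\perp)^\perp,\qquad\Lambda_{a_1,a_2}=\Lambda_{a_1}\cap\Lambda_{a_2}.
$$
For every subspace $S\subset K$ we have $\det(\cO\cap S^\perp)=\det\cO\cdot\det(\cO^\vee\cap S)$. Hence $\Lambda_b$ has rank $n$ and $\det\Lambda_b\ll\|b\|^c$. For an independent pair, $\Lambda_{a_1,a_2}$ has rank $d-2c$ and
\begin{equation}\label{det}
\det\Lambda_{a_1,a_2}=\det\cO\cdot\|\Omega\|/g(\Omega).
\end{equation}
Since $d-2c\ge2c$, there is a constant $C_1\ge1$ such that, for an independent pair,
\begin{equation}\label{l1}
\lambda_1(\Lambda_{a_1,a_2})\le C_1\max\{\|a_1\|,\|a_2\|\}.
\end{equation}

\section{Pairs with a common multiplier}

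A {\it triple} of size $(U,T)$ consists of nonzero $a_1,a_2,b\in\cO$ with
$$
\|a_1\|,\|a_2\|\le U,\qquad\|b\|\le T,\qquad a_1b\in V,\quad a_2b\in V.
$$
Let $I(U,T)$ count the triples in which $(a_1,a_2)$ is independent, and let $D(U,T)$ count the others.

\begin{lem}\label{triples}
For $1\le U\le T$ we have
$$
I(U,T)\ll U^{2n+\eps}\,T^{d-2c}\qquad\text{and}\qquad D(U,T)\ll(UT)^{n+\eps}.
$$
\end{lem}

\begin{proof}
(1) By \eqref{d1} and \eqref{l1},
\begin{equation}\label{red}
I(U,T)\ll(T/U)^{d-2c}I(U,C_1U).
\end{equation}
Let $0<\|b\|\le C_1U$. The minima of $\Lambda_b$ are at least $1$, their product is $O(U^c)$, and $n-2c+1\ge c+1$. So $\lambda_{2c}(\Lambda_b)\le U_1$, where $U_1=C_2U^{c/(c+1)}$.

Let $v_1,\dots,v_s$ be the vectors of a reduced basis of $\Lambda_b$ for which $\lambda_i\le U_1$. Then $s\ge2c$. If $a_1,a_2$ are nonzero and dependent, then $a_2/a_1$ is a quotient of two elements of $V^\perp$. Such quotients lie on a variety of dimension at most $2c-1$. Hence $\Omega$ does not vanish identically on pairs taken in the span of $v_1,\dots,v_s$. It follows that at least half of the pairs of vectors $\sum u_iv_i$ with $|u_i|\le4cU_1/\lambda_i$ are independent. Thus $\Lambda_b$ contains $\gg\Lambda_b(U_1)^2$ independent pairs of norm at most $U_2=C_3U_1$.

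For large $U$ we have $U_2\le U$ and $\Lambda_b(U)\ll(U/U_1)^n\Lambda_b(U_1)$. Summing over $b$ and using \eqref{red}, we get
$$
I(U,C_1U)\ll(U/U_2)^{2n}I(U_2,C_1U)\ll(U/U_2)^{2n+d-2c}I(U_2,C_1U_2).
$$
After $O(\log\log U)$ steps the size is bounded. So $I(U,C_1U)\ll U^{2n+d-2c+\eps}$, and \eqref{red} gives the first bound.

(2) For a dependent triple, put $\xi=a_1/a_2$ and $x=a_2b$. By the divisor bound, each $(\xi,x)$ comes from $O((UT)^\eps)$ triples. By symmetry we may assume $|\N\xi|\le1$. Let $\gd$ be the denominator ideal of $\xi$. We fix $j=\dim(V^\perp\cap\xi V^\perp)$, which lies between $1$ and $c$. We also fix dyadic ranges $\N\gd\asymp H^d$ and $|\sigma\xi|\asymp X_\sigma$, with $1\le H\le U$. There are $O(U^\eps)$ choices.

The element $x$ lies in $\gd$ and in $V\cap\xi^{-1}V$, a space of dimension $n-c+j$. By Lemma \ref{box}, each $\xi$ gives $O((UT/H)^{n-c+j})$ values of $x$.

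Next we count the $\xi$. The space $V^\perp\cap\xi^{-1}V^\perp$ has nonzero intersection with a fixed subspace of $V^\perp$ of dimension $c-j+1$. So $\xi=t/t'$ with $t\in V^\perp$ and $t'$ in that subspace. The points $(\sigma\xi/X_\sigma)_\sigma$ therefore lie in a bounded semialgebraic set of bounded complexity and of real dimension at most $2c-j$. Such a set is covered by $O(\rho^{-(2c-j)})$ balls of radius $\rho\le1$ (see \cite[Chapter 5]{YC}). Two distinct values satisfy $|\N(\xi-\xi')|\gg H^{-2d}$. As $\prod X_\sigma\ll1$, the corresponding points are at distance $\gg H^{-2}$. Hence there are $O(H^{4c-2j})$ values of $\xi$.

The number of $(\xi,x)$ is thus $\ll(UT)^{n-c+j}H^{5c-3j-n}$. This is $O((UT)^n)$, because $5c-3j-n\le2(c-j)$ and $H^2\le UT$.
\end{proof}

We now show that the determinant \eqref{det} is rarely small. The arithmetic part of the next lemma is a uniform version of Ekedahl's sieve \cite{Ek}.

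\begin{lem}\label{sieve}
There exists $\theta=\theta(d)>0$ with the following property. Let $S\subset K$ be any subspace of dimension $n$, let $\Lambda=\cO\cap S$, and suppose $\lambda_n(\Lambda)\le U/\Delta$ with $\Delta\ge1$. The number of $(a_1,a_2)\in\Lambda^2$ with $\|a_1\|,\|a_2\|\le U$ and
\begin{equation}\label{small}
\|\Omega\|\le U^{2c}/\Delta\qquad\text{or}\qquad g(\Omega)\ge\Delta
\end{equation}
is $O(U^\eps\Delta^{-\theta}\Lambda(U)^2)$, uniformly in $S$.
\end{lem}

\begin{proof}
(1) Let $\mathbf k$ be an algebraically closed field whose characteristic is zero or large. Then $\cO\otimes\mathbf k=\mathbf k^d$, and \eqref{gp} holds for the span of the $t_i$. We claim that, for every subspace $S'\subset\mathbf k^d$ of dimension $n$, the zero set of $\Omega$ in $S'\times S'$ has codimension at least $2$.

Indeed, $\Omega=0$ means that $a_1t=a_2t'$ for some $t,t'$ in that span, not both zero. Suppose for instance that $t$ is nonzero and has exactly $j$ zero coordinates. The points $(t:t')$ of this kind form a family of dimension at most $2c-1-j$. Each of them imposes at least $\dim(S't)\ge n-j$ linear conditions on $(a_1,a_2)$. So the codimension is at least $n-2c+1\ge2$.

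(2) In a reduced basis of $\Lambda$, our pairs lie in a box $\mathcal B\subset\Z^{2n}$ with sides at least $\Delta$ and with $|\mathcal B|\asymp\Lambda(U)^2$. The coordinates of $\Omega$ become integral polynomials with coefficients $\ll U^{O(1)}$. Their common content is bounded. For a large prime $p$ does not divide it, by (1) applied to $\Lambda/p\Lambda\subset\cO/p\cO$. For each remaining $p$, its $p$-adic valuation is bounded, by (1) and the compactness of the Grassmannian over $\Q_p$.

In the same way, compactness over $\R$ shows that the maximum of $\|\Omega\|$ on the real box is $\gg U^{2c}$. By the Remez inequality \cite{BG}, the set where $\|\Omega\|\le U^{2c}/\Delta$ has relative volume $O(\Delta^{-1/(2c)})$. Davenport's principle now deals with the first condition in \eqref{small}.

(3) Fix $m\ge\Delta$, and let $\pi_m$ be the proportion of points of $\mathcal B$ at which $m\mid\Omega$. Unless $\pi_m\ll1/\Delta$, some cube with $\ell\ll1/\pi_m$ points on each side contains more than $2c\ell^{2n-1}$ of them. These points lie on no hypersurface of degree at most $2c$. Take the origin at a corner of the cube. By Cramer's rule, $m$ divides the content multiplied by a nonzero integer of size $\ll\ell^{O(1)}$. In both cases we obtain $\pi_m\ll\Delta^{-\theta'}$, with $\theta'=\theta'(d)>0$.

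(4) By a {\it line} we mean a line of $\mathcal B$ parallel to a coordinate axis. The zero set of $\Omega$ in $\CC^{2n}$ has bounded degree and codimension at least $2$. Hence the lines whose complexification meets it cover a proportion $O(1/\Delta)$ of $\mathcal B$. We remove their points. On any other line, the coordinates of $\Omega$ have no common root, so they generate an ideal containing a positive integer $\ll U^{O(1)}$. Therefore $g(\Omega)$ takes at most $L\ll U^\eps$ values on such a line.

Suppose that the remaining points with $g(\Omega)\ge\Delta$ form a proportion $\pi>0$ of $\mathcal B$, and put $\beta=\pi/(4nL)$. Whenever those with a given value of $g(\Omega)$ fill a proportion less than $\beta$ of a line, we delete them from that line, and we repeat this as long as possible. Altogether we delete a proportion at most $2nL\beta=\pi/2$ of $\mathcal B$. So some value $m\ge\Delta$ survives, on a set which fills a proportion at least $\beta$ of every line that it meets. By induction on the dimension, this set fills a proportion at least $\beta^{2n}$ of $\mathcal B$. From (3) we conclude that $\pi\ll U^\eps\Delta^{-\theta'/(2n)}$.
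\end{proof}

\section{A bilinear estimate}

\begin{prop}\label{P}
For every $\eta>0$ there exists $\delta=\delta(d,\eta)>0$ with the following property. Let $UT=B\ge2$ and $B^{c+\eta}\le U^d\le B^{d/2-\eta}$. Let $f:\cO\to[-1,1]$ be supported on $0<\|a\|\le U$. Assume that
\begin{equation}\label{hyp}
\Bigl|\sum_{a\in\mathcal C,\ a\equiv a_0\bmod m}f(a)\Bigr|\le mU^dB^{-\eta}
\end{equation}
for every cube $\mathcal C\subset K\otimes\R$, every integer $m\ge1$ and every $a_0\in\cO$. Then
$$
\sum_{\substack{b\in\cO\\0<\|b\|\le T}}\Bigl|\sum_{a\in\Lambda_b}f(a)\Bigr|\ll B^{n-\delta}.
$$
\end{prop}

\begin{proof}
Put $X=U^{2n}T^{d-2c}$. Then $T^dX=B^{2n}$ and
$$
X/B^n=U^n/T^c\ge B^\eta,\qquad T/U\ge B^{2\eta/d}.
$$
We call a quantity {\it negligible} if it is $O(XB^{-\delta})$ for some $\delta=\delta(d,\eta)>0$. By Cauchy's inequality, it is enough to show that the sum
$$
\Sigma=\sum f(a_1)f(a_2),
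$$
taken over the triples of size $(U,T)$, is negligible. Let $\Delta=B^{\delta_0}$, where $\delta_0>0$ is small in terms of $d$ and $\eta$. The following four sets of triples have negligible cardinality.

(i) The dependent triples. This follows from Lemma \ref{triples}.

(ii) The independent triples with $\lambda_{d-2c}(\Lambda_{a_1,a_2})>T/\Delta$. By \eqref{d2} and \eqref{l1}, their number is
$$
\ll\Delta^{-1}(T/U)^{d-2c}I(U,C_1U)\ll XB^\eps/\Delta.
$$

(iii) The triples with $\lambda_n(\Lambda_b)>U/\Delta$. Put $U'=U/\Delta^2$. Since $\lambda_1(\Lambda_b)\ll T^{c/n}$, we have $\lambda_1(\Lambda_b)\le U'$ for large $B$. By \eqref{d2}, the number of these triples is
$$
\ll\Delta^{4n-2}\bigl(I(U',T)+D(U',T)\bigr)\ll B^\eps(X\Delta^{-2}+\Delta^{4n}B^n).
$$

(iv) The triples outside (iii) which satisfy \eqref{small}. We apply Lemma \ref{sieve} to each $\Lambda_b$ and sum over $b$. By Lemma \ref{triples}, the result is $O(XB^\eps\Delta^{-\theta})$.

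Now define
$$
\psi(a_1,a_2)=\frac{1}{\max\{\|\Omega\|,U^{2c}/\Delta\}},\qquad
\Psi(a_1,a_2)=\frac{\beta_{d-2c}T^{d-2c}}{\det\cO}\,\psi(a_1,a_2)\sum_{m<\Delta,\ m\mid\Omega}\varphi(m).
$$
Consider an independent pair which satisfies neither \eqref{small} nor the condition in (ii). For it, \eqref{asy} and \eqref{det} give $\Psi=\Lambda^*_{a_1,a_2}(T)(1+O(\Delta^{-1}))$. For every other independent pair, \eqref{min} and \eqref{l1} give
$$
\Psi\ll T^{d-2c}/\det\Lambda_{a_1,a_2}\ll\Lambda^*_{a_1,a_2}(T).
$$
So the sum of $\Psi$ over those pairs is negligible, by (ii), (iii) and (iv). Finally there are $O(U^{2d-1})$ dependent pairs, and the sum of $\Psi$ over them is $O(X\Delta^3/U)$. Thus $\Sigma$ differs by a negligible amount from
$$
\Sigma'=\sum_{a_1,a_2}f(a_1)f(a_2)\Psi(a_1,a_2).
$$

Fix $a_2$ and $m$, and cover the range of $a_1$ by $O(\Delta^{5d})$ disjoint cubes of side $U/\Delta^5$. On each cube, $\psi$ is at most $\Delta U^{-2c}$ and varies by $O(\Delta^{-3}U^{-2c})$. Replacing $\psi$ by a constant on each cube changes $\Sigma'$ by $O(X/\Delta)$. The condition $m\mid\Omega$ depends only on $a_1$ modulo $m$, so \eqref{hyp} applies. We obtain
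$$
\Sigma'\ll X/\Delta+\Delta^{O(1)}XB^{-\eta},
$$
which is negligible when $\delta_0$ is small enough.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Fix $0<\eta\le1/10$. If $|\N x|\le B^{d-\eta}$, then some conjugate of $x$ has modulus at most $B^{1-\eta/d}$. This happens for $O(B^{n-\eta/d})$ points $x\in M$ with $\|x\|\le B$, and we discard them.

Let $x,y$ be as in the theorem. The prime ideals above a rational prime have the same norm and are conjugate under $G$. Since $\N x=\N y$, we can therefore match the prime factors of $(x)$ with those of $(y)$, and write
$$
(x)=\prod_{\sigma\in G}\ga_\sigma,\qquad(y)=\prod_{\sigma\in G}\sigma\ga_\sigma .
$$
Define $w_\sigma$ by $\N\ga_\sigma=B^{w_\sigma}$. For $J\subset G$, put $w_J=\sum_{\sigma\in J}w_\sigma$. Then $d-\eta\le w_G\le d$.

\subsection{One large factor}

Suppose that $w_\sigma\ge c+\eta$ for some $\sigma$. The ideal $\ga=\prod_{\tau\ne\sigma}\ga_\tau$ has norm at most $B^{n-\eta}$. The number $\kappa=y/\sigma(x)$ has norm $1$ and generates $\prod_{\tau\ne\sigma}\tau\ga_\tau(\sigma\ga_\tau)^{-1}$. By the divisor bound, each $\ga$ leaves $O(B^\eps)$ possibilities for $(\sigma,\kappa)$.

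Since $y\notin\cG x$, the subspace $\{v\in V\mid\kappa\sigma(v)\in V\}$ is proper. It contains $O\bigl((B/\lambda_1(M\cap\ga))^{n-1}\bigr)$ nonzero points of $M\cap\ga$ of norm at most $B$, and $x$ is one of them. By Lemma \ref{short}, this case contributes $O(B^{n-\eta/n+\eps})$ to $E(B)$.

\subsection{A group of factors of intermediate size}

Suppose that $w_\sigma<c+\eta$ for all $\sigma$, and that some $J\subset G$ satisfies
\begin{equation}\label{win}
c+2\eta\le w_J\le d/2-2\eta .
\end{equation}
Then $J$ contains two distinct elements $\sigma,\tau$ with $w_\sigma,w_\tau\ge\eta/d$.

For $\rho\in J$, Minkowski's theorem gives a nonzero $\alpha_\rho\in\ga_\rho$ all of whose conjugates have modulus $\asymp(\N\ga_\rho)^{1/d}$. The ideals $(\alpha_\rho)\ga_\rho^{-1}$ have bounded norm. Hence, for a fixed positive integer $h$, we can write
$$
hx=ab,\qquad hy=a'b',\qquad a=\prod_{\rho\in J}\alpha_\rho,\qquad a'=\prod_{\rho\in J}\rho(\alpha_\rho),
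$$
with $b,b'\in\cO$ and $\N b'=\N b$. Let $P_\rho$ be the least power of $2$ with $\|\alpha_\rho\|\le P_\rho$. We fix $J,\sigma,\tau$ and the $P_\rho$; there are $O(B^\eps)$ choices. Put $U=\prod P_\rho\asymp B^{w_J/d}$. Then $\|a\|\le U$ and $\|b\|,\|b'\|\le T$, where $T$ is a constant multiple of $B/U$. By the divisor bound, each $b$ leaves $O(B^\eps)$ possibilities for $b'$.

Take a prime $q\asymp B^\gamma$ which splits completely in $K$, where $0<\gamma\le\eta/(2d^2)$ will be chosen below. We discard the $O(B^n/q)$ points $x$ with $q\mid\N x$. For large $B$, the numbers $\alpha_\rho$, $b'$ and $t_1$ are then units modulo $q$. Fix a prime ideal $\mathfrak q$ above $q$, and identify $\cO/q\cO$ with $\mathbb F_q^G$ by $z\mapsto(\rho z\bmod\mathfrak q)_\rho$. For $s\in\mathbb F_q^*$, let $e_s$ be the element with coordinate $s$ at the identity of $G$ and with coordinate $1$ elsewhere.

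Let $\br$ denote a class of $(\alpha_\rho)_{\rho\in J}$ in $((\cO/q\cO)^*)^J$. We let $\mathbb F_q^*$ act on these classes: $s\br$ is obtained by multiplying $\alpha_\sigma$ by $e_s$ and $\alpha_\tau$ by $e_s^{-1}$. Since $y\in V$, we have
\begin{equation}\label{cong}
\Tr(t_1a'b')\equiv0\pmod q .
\end{equation}
The action of $s$ leaves $a$ unchanged modulo $q$. It multiplies the coordinate of $a'$ at $\sigma^{-1}$ by $s$, and the coordinate at $\tau^{-1}$ by $s^{-1}$. The left side of \eqref{cong} thus becomes $u_1s+u_2s^{-1}+u_3$ with $u_1\ne0$. Consequently, for given $b'$ and $\br$, at most two of the classes $s\br$ satisfy \eqref{cong}.

Let $f_\br(a)$ be the number of tuples $(\alpha_\rho)$ in the class $\br$ with $\|\alpha_\rho\|\le P_\rho$ and with product $a$. Put $Q_\br(b)=\sum_{a\in\Lambda_b}f_\br(a)$. The number of points $x$ under consideration is at most the sum of $Q_\br(b)$ over all $b$, $b'$ and $\br$ satisfying \eqref{cong}. We compare $Q_\br(b)$ with the mean of $Q_{s\br}(b)$ over $s$, and we find that this sum is
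\begin{equation}\label{split}
\ll\frac{B^\eps}{q}\sum_b\sum_\br Q_\br(b)+B^\eps q^{d^2}\max_{\br,s}\sum_b|Q_\br(b)-Q_{s\br}(b)| .
\end{equation}
Here $0<\|b\|\le T$. The double sum counts factorizations of nonzero elements of $\cO\cap V$ of norm at most $UT\ll B$. So it is $O(B^{n+\eps})$.

For the last sum we apply Proposition \ref{P} to $f=f_\br-f_{s\br}$, which is $O(B^\eps)$. To check \eqref{hyp}, put $P=\min\{P_\sigma,P_\tau\}\gg B^{\eta/d^2}$. We claim that
\begin{equation}\label{canc}
\sum_{a\in\mathcal C,\ a\equiv a_0\bmod m}f(a)\ll U^d\,mq/P .
\end{equation}
This is trivial if $mq>P$. Otherwise, fix the $\alpha_\rho$ with $\rho\ne\sigma,\tau$. The pair $(\alpha_\sigma,\alpha_\tau)$ then runs over certain residue classes modulo $mq$, inside a semialgebraic region which is the same for $\br$ and $s\br$. The number of classes is also the same. Indeed, lift $e_s$ to a unit $e$ modulo $mq$. The map $(\alpha_\sigma,\alpha_\tau)\mapsto(e\alpha_\sigma,e^{-1}\alpha_\tau)$ preserves $a$ modulo $m$, so it is a bijection between the two sets of classes. When we apply Davenport's principle to each class, the main terms therefore cancel, and the errors add up to $O((P_\sigma P_\tau)^dmq/P)$. Summing over the other $\alpha_\rho$ gives \eqref{canc}.

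By \eqref{win} and \eqref{canc}, Proposition \ref{P} applies to $B^{-\eps}f$ for large $B$, with $UT$ in place of $B$ and $\eta/(3d^2)$ in place of $\eta$. The resulting $\delta$ does not depend on $\gamma$. Hence \eqref{split} is
$$
\ll B^{n+\eps}\bigl(B^{-\gamma}+B^{d^2\gamma-\delta}\bigr).
$$
We choose $\gamma\le\delta/(2d^2)$. This case then contributes $O(B^{n-\delta'})$ to $E(B)$, with $\delta'=\delta'(d,\eta)>0$.

\medskip
If $d>4c$, the proof is now complete with $\eta=1/10$. Indeed, suppose that all the $w_\sigma$ are less than $c+\eta$, and add them one at a time. The first partial sum which reaches $c+2\eta$ is less than $2c+3\eta\le d/2-2\eta$. So \eqref{win} holds.

\subsection{The limiting case $d=4c$}

It remains to treat the points for which $d=4c$, all the $w_\sigma$ are less than $c+\eta$, and no $J$ satisfies \eqref{win}. The interval in \eqref{win} has length $c-4\eta$. So the $w_\sigma$ which are at most $c-4\eta$ have a sum less than $c+2\eta$. At least three of the $w_\sigma$ must then lie in $[c-4\eta,c+\eta]$.

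We show that this happens for a proportion of the points $x$ which tends to $0$ with $\eta$. The argument is that of Erd\H os for the multiplication table. Here implied constants are independent of $\eta$, and $B\to\infty$ with $\eta$ small and fixed. Put $z=B^\eta$ and $L=\log(1/\eta)$. By Lemma \ref{box}, an ideal $\ga$ divides $O(B^n(\N\ga)^{-3/4})$ of the nonzero points. A prime ideal of large prime norm $p$ cuts out a sublattice of index $p$ in $M$. These two facts and the prime ideal theorem have the following consequences.

(i) Only $o(B^n)$ points have $p^2\mid\N x$ for some $p>z$.

(ii) The logarithm of the part of $|\N x|$ composed of primes $p\le z$ has mean $O(\log z)$. So this part exceeds $B^{\eta^{0.9}}$ for only $O(\eta^{0.1}B^n)$ points.

(iii) The number of primes $z<p\le B^{1/3}$ dividing $\N x$ has mean $L+O(1)$ and variance $O(L)$. At most $3d$ larger primes divide $\N x$. So $\N x$ has more than $3L/2$ prime factors $p>z$ for only $O(B^n/L)$ points.

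Take a point outside these three sets. Among the three ideals $\ga_\sigma$ found above, choose one with the fewest prime factors above primes $p>z$, and let $\ga$ be the product of these factors. Then $\N\ga$ is a product of at most $L/2$ distinct primes $p>z$, and
$$
B^{c-2\eta^{0.9}}\le\N\ga\le B^{c+\eta}.
$$
By \eqref{min}, the ideal $\ga$ divides $\ll B^n/\N\ga+(B/\lambda_1(M\cap\ga))^{n-1}$ nonzero points. By Lemma \ref{short}, the second terms add up to $o(B^n)$.

The largest prime factor $\mathfrak p$ of $\ga$ has norm at least $B^{1/L}$. When the other factors are fixed, the sum of $1/\N\mathfrak p$ is therefore $O(L\eta^{0.9})$. It follows that
$$
\sum_\ga\frac1{\N\ga}\ll L\eta^{0.9}\sum_{j\le L/2}\frac{(L+O(1))^j}{j!}\ll L\eta^{0.9}(2e)^{L/2}\ll L\eta^{0.05}.
$$
Altogether, $\limsup E(B)/B^n\ll1/L$. Letting $\eta$ tend to $0$ ends the proof of Theorem \ref{T2}. \qed

\section{Proof of Theorem \ref{T1} and Corollary \ref{C}}

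\subsection{Large representations}

We use the following consequence of Evertse's theorem on sums of $S$-units \cite[Theorem 1]{Ev}, which rests on the Subspace Theorem. {\it Let $z_0,\dots,z_k\in\cO$ have sum zero, and suppose that no proper nonempty subsum vanishes. Then $|z_i/z_j|\ll|\N(z_0\cdots z_k)|^{C}$, where $C$ and the implied constant depend only on $K$ and $k$.} This is the only ineffective step of the paper.

\begin{lem}\label{sub}
{\rm (i)} Let $V'\subset K$ be a subspace of dimension $r$. The number of ideals $(x)$ with $x\in\cO\cap V'$ and $0<|\N x|\le Z$ is $O_{V'}(Z^{r/d+\eps})$.

{\rm (ii)} There is a constant $C$ such that $\|x\|\ll|\N x|^C$ for all $x\in M$ outside finitely many proper subspaces of $V$.
\end{lem}

\begin{proof}
We prove (i) by induction on $r$, the case $r=0$ being empty. Consider the relations $\sum_\sigma\gamma_\sigma\sigma=0$ on $V'$, with $\gamma_\sigma\in\cO$, whose support is minimal. Up to scalars there are finitely many, and they span all relations. Outside finitely many proper subspaces of $V'$, no proper subsum of such a relation vanishes at $x$. The induction hypothesis deals with these subspaces.

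Take the equivalence relation on $G$ generated by lying in a common minimal support. It is invariant under left multiplication, so its classes are the cosets $\sigma G_0$ of a subgroup $G_0$. For the remaining $x$, Evertse's theorem gives
\begin{equation}\label{ratio}
|\sigma x/\tau x|\ll|\N x|^{O(1)}\qquad\text{whenever }\sigma G_0=\tau G_0 .
\end{equation}
Let $K_0$ be the fixed field of $G_0$. Multiplication by an element of $K_0$ preserves each minimal relation, hence it preserves $V'$. After multiplying $x$ by a unit of $K_0$, we may assume that the conjugates of $\N_{K/K_0}x$ have comparable moduli. Then \eqref{ratio} gives $\|x\|\ll Z^{O(1)}$. Such points with $0<|\N x|\le Z$ are covered by $O(Z^\eps)$ boxes $|\sigma x|\le T_\sigma$ with $\prod T_\sigma\ll Z$. Lemma \ref{box} now gives (i).

For $V'=V$, every set of $n+1$ elements of $G$ is a minimal support. Hence $G_0=G$, and \eqref{ratio} gives (ii).
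\end{proof}

\begin{lem}\label{cusp}
Let $Y\ge1$. The set of $x\in V\otimes\R$ with $|\N x|\le Z$ and $\|x\|>YZ^{1/d}$ has volume $O(Y^{-1/2}Z^{n/d})$. On the points of $M$ in this set, the norm takes $O(Y^{-1/2}Z^{n/d}+Z^{(n-1)/d+\eps})$ values.
\end{lem}

\begin{proof}
When $\N x\ne0$, put $k_\sigma=\lceil\log_2(|\sigma x|/|\N x|^{1/d})\rceil$ and $k=\max k_\sigma$. Then $0\le\sum k_\sigma<d$ and $2^k\gg Y$, and $x$ lies in the box $|\sigma x|\le2^{k_\sigma}Z^{1/d}$. For each $k$ there are $O((1+k)^d)$ such boxes. The sum of the $n$ smallest $k_\sigma$ is at most $-nk/(d-1)+O(1)$. By general position, the box therefore meets $V\otimes\R$ in a set of volume $O(2^{-3k/4}Z^{n/d})$. Summing over the boxes proves the first assertion.

By Lemma \ref{sub}, apart from $O(Z^{(n-1)/d+\eps})$ values, we need only consider the boxes with $k\ll\log Z$. If the points of $M$ in a box span $V$, their number is bounded by a constant times the above volume. If they do not, their number is $O(Z^{(n-1)/d})$, by Lemma \ref{box}. The second assertion follows.
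\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Lemma \ref{cusp} shows that $A_F$ is finite. Let $B=YZ^{1/d}$ with $Y$ large, and consider the $\cG$-invariant region
$$
\mathcal R=\{x\in V\otimes\R\mid\ |\N x|\le Z,\ \|gx\|\le B\text{ for all }g\in\cG\}.
$$
Its volume, normalized so that $M$ has covolume $1$, is $(A_F+O(Y^{-1/2}))Z^{n/d}$. Only $O(B^{n-1})$ points of $M\cap\mathcal R$ are fixed by a nontrivial element of $\cG$. The orbit of any other point $x$ meets $M$ in exactly $\nu(x)$ points. We apply Davenport's principle in each residue class modulo a period of $\nu$. It shows that the number of orbits which meet $M\cap\mathcal R$ is
$$
W_FA_FZ^{n/d}+O(Y^{-1/2}Z^{n/d}+B^{n-1}).
$$
At most $E(B)$ of these orbits have the same norm as another one. Lemma \ref{cusp} bounds the number of integers which have a representation outside $\mathcal R$. Hence both error terms in Theorem \ref{T1} are
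$$
\ll Y^{-1/2}Z^{n/d}+Z^{(n-1)/d+\eps}+B^{n-1}+E(B).
$$
We now use Theorem \ref{T2}. In general, we let $Z$ and then $Y$ tend to infinity. When $n>3d/4$, we take for $Y$ a sufficiently small power of $Z$. \qed

\subsection{Proof of Corollary \ref{C}}

Here $d=\varphi(k)$ is even and $M=\Z[\zeta]\cap V$. The form is in general position by Vandermonde's determinant. Let $\phi_k$ be the $k$-th cyclotomic polynomial and put $t=1/\phi_k'(\zeta)$. By Euler's formulae, $V^\perp$ is spanned by $t,t\zeta,\dots,t\zeta^{c-1}$. The condition $\kappa\sigma(V)=V$ is equivalent to $\sigma(V^\perp)=\kappa V^\perp$. We shall see that $\kappa$ is a unit for every element of $\cG$. Then $\cG$ preserves $M$, and $W_F=1/|\cG|$.

If $c=1$, every $\sigma$ occurs, with $\kappa=\pm\sigma(t)/t$. This is a unit, since $t$ generates the inverse different. So $|\cG|=2d$.

Let $c\ge2$, and suppose that $\sigma$ occurs. For some $\mu\ne0$ we have $\mu\,\sigma(\zeta)^i=P_i(\zeta)$ for $0\le i<c$, with $P_i\in\Q[X]$ of degree less than $c$. Since $2c-2<d$, the relations $P_{i-1}P_{i+1}=P_i^2$ hold in $\Q[X]$. Thus $(P_1/P_0)^{c-1}=P_{c-1}/P_0$, and $P_1/P_0$ is a homography with rational coefficients.

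This homography permutes the primitive $k$-th roots of unity. So it preserves the unit circle as well as the real line, and hence the pair $\{1,-1\}$. In the coordinate $u=(1+X)/(1-X)$ it is $u\mapsto\lambda u$ or $u\mapsto\lambda/u$, with $\lambda\in\Q$. Taking norms at $X=\zeta$, we find that $\lambda^d$ equals $1$ or $(\phi_k(-1)/\phi_k(1))^2$. The latter number is $1$ or $p^{\pm2}$ for a prime $p$. As $d>2$, we get $\lambda=\pm1$, that is, $\sigma(\zeta)\in\{\pm\zeta,\pm\zeta^{-1}\}$.

Conversely, each such automorphism occurs, with $\kappa=\pm1$ or $\kappa=\pm\zeta^{n-1}$. Finally, $-\zeta$ is a conjugate of $\zeta$ exactly when $4\mid k$. So $|\cG|=8$ if $4\mid k$, and $|\cG|=4$ otherwise. \qed

\begin{thebibliography}{F--L--W}

\bibitem[B--G]{BG} Yu.A.~Brudnyi and M.I.~Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 37} (1973), 344--355.

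\bibitem[Dan]{Dan} S.~Daniel, \emph{On the divisor-sum problem for binary forms}, J. reine angew. Math. {\bf 507} (1999), 107--129.

\bibitem[Dav]{Dav} H.~Davenport, \emph{On a principle of Lipschitz}, J. London Math. Soc. {\bf 26} (1951), 179--183; corrigendum, {\bf 39} (1964), 580.

\bibitem[Ek]{Ek} T.~Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Pauli {\bf 40} (1991), 53--59.

\bibitem[E--M]{EM} P.~Erd\H os and K.~Mahler, \emph{On the number of integers which can be represented by a binary form}, J. London Math. Soc. {\bf 13} (1938), 134--139.

\bibitem[Ev]{Ev} J.-H.~Evertse, \emph{On sums of $S$-units and linear recurrences}, Compositio Math. {\bf 53} (1984), 225--244.

\bibitem[F--L--W]{FLW} \'E.~Fouvry, C.~Levesque and M.~Waldschmidt, \emph{Representation of integers by cyclotomic binary forms}, Acta Arith. {\bf 184} (2018), 67--86.

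\bibitem[F--W]{FW} \'E.~Fouvry and M.~Waldschmidt, \emph{Sur la repr\'esentation des entiers par les formes cyclotomiques de grand degr\'e}, Bull. Soc. Math. France {\bf 148} (2020), 253--282.

\bibitem[H]{H} C.~Hooley, \emph{On binary cubic forms}, J. reine angew. Math. {\bf 226} (1967), 30--87.

\bibitem[M]{M} J.~Maynard, \emph{Primes represented by incomplete norm forms}, Forum Math. Pi {\bf 8} (2020), e3.

\bibitem[S--W]{SW} P.~Salberger and T.D.~Wooley, \emph{Rational points on complete intersections of higher degree, and mean values of Weyl sums}, J. London Math. Soc. (2) {\bf 82} (2010), 317--342.

\bibitem[S]{S} C.L.~Stewart, \emph{On the number of solutions of decomposable form inequalities}, arXiv:2410.01097.

\bibitem[S--X]{SX} C.L.~Stewart and S.Y.~Xiao, \emph{On the representation of integers by binary forms}, Math. Ann. {\bf 375} (2019), 133--163.

\bibitem[T]{T} J.L.~Thunder, \emph{Decomposable form inequalities}, Ann. of Math. (2) {\bf 153} (2001), 767--804.

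\bibitem[Y--C]{YC} Y.~Yomdin and G.~Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. {\bf 1834}, Springer, Berlin, 2004.

\end{thebibliography}
\end{document}
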